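\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb}
\title[Graph products of automaton groups]{Graph products of automaton groups and the self-similarity of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\gam}{\Gamma}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\begin{abstract}
We prove that the class of torsion-free groups generated by bireversible automata is closed under graph products, and in particular under free products. This hypothesis is optimal for free products: if $A$ and $B$ are finitely generated, torsion-free and one-ended, then $A*B$ is generated by a finite invertible automaton if and only if both $A$ and $B$ are generated by bireversible automata. The same construction shows that every right-angled Artin group has a faithful self-similar action on a regular rooted tree, as does every graph product of torsion-free irreducible arithmetic lattices.
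\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{Overview}
This paper concerns the problem of building self-similar groups out of smaller ones by free products and graph products. Macalister Brough, W\"achter and Welker \cite{BWW} record as open the question of whether a free product of two automaton groups is an automaton group, together with its analogue for self-similar groups. They point out that no general construction for such products appears to be known (see also the survey \cite{RW}).

We give such a construction, and it works for all graph products. We then prove a converse, which determines exactly when a free product of two torsion-free one-ended groups is an automaton group.

\subsection{Graph products of automaton groups}
Let $X$ be a finite alphabet and let $X^*$ be the rooted tree of finite words over $X$. A {\bf self-similar structure} on a group $G$ consists of a right action of $G$ on $X$ and of elements $g|_x\in G$, for $g\in G$ and $x\in X$, which satisfy
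\[(gh)|_x=g|_x\,h|_{x\cdot g}.\]
These data extend to words by the rules
\[(xu)\cdot g=(x\cdot g)(u\cdot g|_x),\qquad g|_{xu}=(g|_x)|_u,\qquad g|_{\emptyset}=g.\]
The elements $g|_u$ are the {\bf sections} of $g$. The structure is {\bf faithful} if the action on $X^*$ is faithful, and a group is {\bf self-similar} if it has a faithful structure. We do not require the action on $X$ to be transitive.

We call $G$ an {\bf automaton group} if it has a faithful structure and a finite generating set $Q$ which is closed under taking sections. Such a set $Q$ is the same thing as the state set of a minimal finite invertible Mealy automaton generating $G$. We call $G$ {\bf bireversible} if we can further arrange that, for each $x\in X$, the map $g\mapsto g|_x$ permutes $Q$ and permutes $Q^{-1}$. This says that the automaton is bireversible in the usual sense.

Let $\gam$ be a finite simplicial graph with a group $G_v$ at each vertex $v$. The {\bf graph product} of these groups is the quotient of their free product by the relations $[G_v,G_w]=1$ for adjacent $v$ and $w$.

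\begin{thm}\label{t:closure}
Every graph product of torsion-free bireversible groups is bireversible.
\end{thm}

Some restriction on torsion is needed. Klimann \cite{Kl} proved that a bireversible group with an element of infinite order has exponential growth. Thus $\bZ/2$ is bireversible, while $\bZ/2*\bZ/2$ is not.

\subsection{The free product problem}
Bireversibility may look like an artifact of the construction. Our second result shows that it is forced.

\begin{thm}\label{t:main}
Let $A$ and $B$ be finitely generated, torsion-free, one-ended groups. The following are equivalent:
\begin{enumerate}
\item $A*B$ is an automaton group.
\item $A*B$ is bireversible.
\item $A$ and $B$ are both bireversible.
\end{enumerate}
\end{thm}

For instance, $(F_2\times F_2)*(F_2\times F_2)$ is an automaton group. On the other hand $\bZ^2*\bZ^2$ is not, although $\bZ^2$ is generated by two adding machines. So the answer to the question above for automaton groups is negative in general, and among the groups of Theorem \ref{t:main} the obstruction is precisely the failure of bireversibility.

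\subsection{Right-angled Artin groups}
The {\bf right-angled Artin group} $A(\gam)$ is the graph product of infinite cyclic groups over $\gam$. Theorem \ref{t:closure} does not apply to it directly, since $\bZ$ is not bireversible. The construction still succeeds if we allow infinitely many states. Below, an {\bf arithmetic lattice} is an irreducible arithmetic lattice in a linear semisimple Lie group without compact factors.

\begin{thm}\label{t:selfsim}
Every right-angled Artin group is self-similar. More generally, a graph product is self-similar whenever each vertex group is infinite cyclic, a torsion-free bireversible group, or a torsion-free arithmetic lattice.
\end{thm}

Finitely many states suffice for some graphs and not for others.

\begin{cor}\label{c:raag}
Suppose that every vertex of $\gam$ has the same link as some other vertex. Then $A(\gam)$ is bireversible. Consequently, every right-angled Artin group is a retract of a bireversible right-angled Artin group. The right-angled Artin group $\bZ^2*\bZ^2$ is self-similar but is not an automaton group.
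\end{cor}

\subsection{Remarks on earlier work}
Automata generating nonabelian free groups were found by Glasner and Mozes \cite{GM}, by Vorobets and Vorobets \cite{VV}, and by Steinberg, Vorobets and Vorobets \cite{SVV}. Free products of groups of order two were treated by Muntyan and Savchuk (see \cite[Theorem 1.10.2]{Nek}) and by Savchuk and Vorobets \cite{SV}. Fedorova and Oliynyk \cite{FO} showed that a free product of groups of finite-state automorphisms again acts faithfully by finite-state automorphisms, but that result does not give closure under sections. For free products in the category of semigroups there are very general positive results \cite{BC,BWW}. They do not apply here, because the semigroup free product of two groups is not a group.

Our proofs adapt several known ideas. Proving faithfulness by controlling the sections of words with a fixed pattern is the strategy of \cite{VV}. The dictionary between bireversible automata and commensurating automorphisms of Cayley graphs is due to Macedo\'nska, Nekrashevych and Sushchansky \cite{MNS}, and was developed in \cite{GM} and by Francoeur \cite{Fr}. The counting argument in Lemma \ref{l:rough} is a variant of the growth gap arguments of \cite{DOP,Sam}. Kapovich \cite{Kap} intersects kernels of virtual endomorphisms much as we do in Lemma \ref{l:faithful}. The closest precedent we know for Section \ref{s:rigid} is a theorem of D'Angeli and Rodaro \cite{DR}: if a reduced, reversible, invertible automaton generates a nonabelian free group, then some component of its dual is bireversible.

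\subsection{Notes and open questions}
Theorem \ref{t:main} does not cover factors with torsion, cyclic factors, or three or more freely indecomposable factors. For self-similar groups with infinitely many states we prove only a sufficient condition, Proposition \ref{p:faithful}. The following two questions are not answered here.

\begin{quest}
For which graphs $\gam$ is $A(\gam)$ an automaton group?
\end{quest}

\begin{quest}
Does every right-angled Artin group have a faithful self-similar structure which is transitive on the alphabet?
\end{quest}

\section{Flexible self-similar structures}
Given a structure on $G$ over $X$, write $\pi(g)\in\Sym(X)$ for the permutation induced by $g$, and write $\Phi_u(g)=g|_u$ for $u\in X^*$. Permutations are composed from left to right. We have
\begin{equation}\label{e:cocycle}
\Phi_u(gh)=\Phi_u(g)\,\Phi_{u\cdot g}(h),\qquad \Phi_{uu'}=\Phi_{u'}\circ\Phi_u.
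\end{equation}
An element acts trivially on $X^*$ if and only if $\pi$ is trivial on all of its sections.

We call the structure {\bf flexible} if for every $g\neq 1$ there is a set $\Omega(g)\subset\Sym(X)$, with at least two elements, such that the following holds: for all $\alpha\in\Omega(g)$ and all $s,r\in X^*$, there is a $t\in X^*$ with
\[\pi(g|_{str})=\alpha.\]
In other words, we can choose the permutation induced by a section of $g$ even when the beginning and the end of the word are imposed on us.

\begin{lemma}\label{l:criterion}
Let $G$ be torsion-free and have a faithful structure. Suppose that each $\Phi_x$, $x\in X$, is a bijection of $G$, and that $\Phi_x^{-1}(g)$ is a section of $g$ for all $g\in G$. Then the structure is flexible.
\end{lemma}
\begin{proof}
Let $g\neq1$, let $O$ be the set of sections of $g$, and put $\Omega(g)=\pi(O)$. If $\Omega(g)$ had one element, then $g$ would act on words letter by letter through a single permutation, and so would have finite order. Hence $|\Omega(g)|\geq2$.

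By hypothesis, $O$ is invariant under each $\Phi_x^{\pm1}$, and every element of $O$ is a section of every other. Given $h\in O$ and words $s,r$, we can therefore choose $t$ with $(g|_s)|_t=\Phi_r^{-1}(h)$. Then $g|_{str}=h$.
\end{proof}

\begin{prop}\label{p:examples}
A faithful bireversible structure on a torsion-free group is flexible. The group $\bZ$ and every torsion-free arithmetic lattice have flexible structures.
\end{prop}
\begin{proof}
Suppose first that each $\Phi_x$ permutes $Q$ and $Q^{-1}$. Given $s'_1,\ldots,s'_n\in Q\cup Q^{-1}$, we can successively choose $s_1,\ldots,s_n\in Q\cup Q^{-1}$ such that the section of $s_i$ at $x\cdot s_1\cdots s_{i-1}$ is $s_i'$. So $\Phi_x$ maps each ball about $1$ onto itself, and hence permutes it. On a finite ball, $\Phi_x^{-1}$ is a positive power of $\Phi_x$. Thus Lemma \ref{l:criterion} applies.

Now let $G$ be a torsion-free arithmetic lattice. Kapovich \cite{Kap} constructs an isomorphism $\phi\colon H\to H'$ between finite index subgroups of $G$, given by conjugation in the ambient group, such that no nontrivial normal subgroup $N$ of $G$ satisfies $N\leq H$ and $\phi(N)\leq N$. The subgroups $H$ and $H'$ have the same covolume and hence the same index. Choose right transversals $\{r_i\}$ and $\{r_i'\}$ with $r_1=r'_1=1$, and define a bijection of $G$ by $\Psi(hr_i)=\phi(h)r_i'$ for $h\in H$. Take the alphabet $X=(H\backslash G)\sqcup(H'\backslash G)$, with sections
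\[g|_{Hr_i}=(r_i')^{-1}\Psi(r_ig),\qquad g|_{H'r_i'}=r_i^{-1}\Psi^{-1}(r_i'g).\]
This is a self-similar structure, and the two displayed maps are mutually inverse. The kernel $N$ of the action on $X^*$ satisfies $N\leq H$ and $\phi(N)\leq N$, so it is trivial. Again Lemma \ref{l:criterion} applies.

Finally, let $G=\bZ$, written additively. Let $X=\{0,1,y_3,y_5\}$. An integer $k$ acts on $\{0,1\}$ by addition modulo $2$, and fixes $y_3$ and $y_5$. With $f(n)=\lfloor 3n/2\rfloor$, put
\[k|_x=f(x+k)-f(x)\quad\text{for }x\in\{0,1\},\qquad k|_{y_3}=3k,\qquad k|_{y_5}=5k.\]
This is a structure because $f(n+2)=f(n)+3$. The permutation $\pi(k)$ records the parity of $k$. Since $f$ is strictly increasing, all sections of a nonzero integer are nonzero.

Let $r$ be a word with exactly $m$ letters from $\{0,1\}$. Reading $r$ one letter at a time, we find an odd integer $d$ such that
\[(k+2^mc)|_r=k|_r+cd\qquad\text{for all }k,c\in\bZ.\]
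So the parity of $k|_r$ depends only on $k$ modulo $2^{m+1}$, and both parities occur. It therefore suffices to show that the sections of any $k\neq0$ meet every residue class modulo $2^{m+1}$.

The letter $0$ sends an even integer $k$ to $3k/2$, so $k$ has an odd section. Since $3$ and $5$ generate $(\bZ/2^{m+2})^\times$, the letters $y_3$ and $y_5$ then produce every odd class modulo $2^{m+2}$. The letter $0$ sends an odd integer $l$ to $(3l-1)/2$, and this produces every class modulo $2^{m+1}$.
\end{proof}

\section{Self-similar structures on graph products}
In this section, $G$ is the graph product of groups $G_v$ over $\gam$. Each $G_v$ has a flexible structure over an alphabet $X_v$, with permutation representation $\pi_v$. Put $P_v=\pi_v(G_v)$.

\subsection{The construction}
Let $\Xi$ be the disjoint union of the sets $X_v$, for all vertices $v$, and of the sets $X_v\times P_w$, for all ordered pairs $(v,w)$ of distinct non-adjacent vertices. We call these sets {\bf blocks}. The vertex groups act on them as follows.
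\begin{enumerate}
\item On the block $X_v$, the group $G_v$ has its given action and sections.
\item On the block $X_v\times P_w$, an element $g\in G_v$ sends $(x,c)$ to $(x\cdot g,c)$. Its section there is $g|_x$ if $c=1$, and is $g$ otherwise.
\item On the block $X_v\times P_w$, an element $g\in G_w$ sends $(x,c)$ to $(x,c\,\pi_w(g))$, with section $g$.
\item In all other cases, an element $g$ of a vertex group fixes the letter and has section $g$.
\end{enumerate}
The coordinate $c$ is thus a switch. It is operated by $G_w$, and it decides whether elements of $G_v$ are replaced by their sections.

These rules give each vertex group a structure over $\Xi$, and hence a homomorphism to the wreath product $G^{\Xi}\rtimes\Sym(\Xi)$. If two vertices are adjacent, then on each block at least one of their two groups falls under rule (4). As the sections of an element of $G_v$ lie in $G_v$, the images of the two groups commute. We therefore obtain a self-similar structure on $G$ over $\Xi$.

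\subsection{Steering the syllables of a word}
Write an element of $G$ as $g=g_1\cdots g_n$, with $g_i\in G_{v_i}$ and with $n$ minimal. We call such an expression {\bf reduced}. Its {\bf syllables} $g_i$ are nontrivial, and its initial segments are reduced. For $U\in\Xi^*$, put
\[g_i(U)=g_i|_{U\cdot g_1\cdots g_{i-1}}\in G_{v_i}.\]
Then $g|_U=g_1(U)\cdots g_n(U)$, and for a letter $\xi\in\Xi$ we have
\[g_i(U\xi)=g_i(U)|_{\xi\cdot g_1(U)\cdots g_{i-1}(U)}.\]
On $G_v$, taking the section at a letter of $\Xi$ is either the identity or the map $\Phi_x$ for some $x\in X_v$. Induction on the length of $W\in\Xi^*$ now gives the following fact.

\medskip
\noindent$(*)$ {\it We have $g_i(UW)=g_i(U)|_r$ for a word $r\in X_{v_i}^*$ which depends only on $W$ and on the elements $g_1(U),\ldots,g_{i-1}(U)$.}
\medskip

The next lemma says that the syllables can be controlled independently.

\begin{lemma}\label{l:steer}
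Let $g_1\cdots g_n$ be reduced, let $\alpha_i\in\Omega(g_i)$ for each $i$, and let $U\in\Xi^*$. There is a word $W\in\Xi^*$ such that $\pi_{v_i}(g_i(UW))=\alpha_i$ for all $i$.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=0$ being empty. Put $v=v_n$. We first claim that $U$ has an extension $U_1$ with the following property.

\medskip
\noindent$(**)$ {\it For every $t\in X_v^*$ there is a word $W_t\in\Xi^*$ such that $g_i(U_1W_t)=g_i(U_1)$ for $i<n$, and $g_n(U_1W_t)=g_n(U_1)|_t$.}
\medskip

If $v_i\neq v$ for all $i<n$, take $U_1=U$ and use the letters of the block $X_v$.

Otherwise, let $j<n$ be the largest index with $v_j=v$. Since the expression is reduced, some syllable strictly between $g_j$ and $g_n$ belongs to a vertex $w\neq v$ which is not adjacent to $v$. We will choose $\beta_l\in\Omega(g_l)$, for $l<n$, so that
\[c_i=\prod_{i<l<n,\ v_l=w}\beta_l\neq1\qquad\text{whenever }i<n\text{ and }v_i=v.\]
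The product is taken in increasing order of $l$. We make the choices from right to left. The product $c_j$ has at least one factor. Fixing all of its factors but one, we have at least two possible values for it, and we choose one different from $1$. Now suppose that $i<i'$ are consecutive indices of syllables in $G_v$, and that $c_{i'}\neq1$. If no syllable between them belongs to $w$, then $c_i=c_{i'}$. If some syllable does, then we again have at least two possible values for $c_i$. The remaining $\beta_l$ are chosen arbitrarily.

By induction, $U$ has an extension $U_1$ with $\pi_{v_l}(g_l(U_1))=\beta_l$ for all $l<n$. Given $x\in X_v$, let $\xi$ be the letter of the block $X_v\times P_w$ for which
\[\xi\cdot g_1(U_1)\cdots g_{n-1}(U_1)=(x,1).\]
For $i<n$ with $v_i=v$, the second coordinate of $\xi\cdot g_1(U_1)\cdots g_{i-1}(U_1)$ is $c_i^{-1}\neq1$. Hence reading $\xi$ leaves the first $n-1$ syllables unchanged, and replaces the last one by its section at $x$. Since the first $n-1$ syllables are unchanged, we may repeat this for each letter of $t$. This proves $(**)$.

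By induction again, there is a word $W'$ with $\pi_{v_i}(g_i(U_1W'))=\alpha_i$ for all $i<n$. By $(*)$ and $(**)$, we have $g_i(U_1W_tW')=g_i(U_1W')$ for all $i<n$ and all $t$. For the same reason, there are words $s,r\in X_v^*$, independent of $t$, such that
\[g_n(U_1W_tW')=g_n|_{str}.\]
Flexibility provides a $t$ for which this element induces $\alpha_n$. The extension $U_1W_tW'$ of $U$ is then as required.
\end{proof}

\begin{prop}\label{p:faithful}
If each vertex group has a flexible structure, then the structure on $G$ over $\Xi$ is faithful.
\end{prop}
\begin{proof}
Let $g=g_1\cdots g_n$ be reduced with $n\geq1$, and put $v=v_n$. By Lemma \ref{l:steer}, for any choice of $\alpha_i\in\Omega(g_i)$ there is a section of $g$ which acts on the block $X_v$ by $\prod_{v_i=v}\alpha_i$. Changing only $\alpha_n$ changes this product. So some section of $g$ moves a letter.
\end{proof}

\subsection{Proofs of Theorems \ref{t:closure} and \ref{t:selfsim}}
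\begin{proof}[Proof of Theorem \ref{t:selfsim}]
Combine Propositions \ref{p:examples} and \ref{p:faithful}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:closure}]
Give each $G_v$ a faithful bireversible structure, with state set $Q_v$. By Propositions \ref{p:examples} and \ref{p:faithful}, the structure on $G$ over $\Xi$ is faithful. For each $\xi\in\Xi$, the restriction of $\Phi_\xi$ to $G_v$ is the identity or some $\Phi_x$, so it permutes $Q_v$ and $Q_v^{-1}$. Hence $\Phi_\xi$ permutes the generating set $Q=\bigcup_vQ_v$ and its inverse.
\end{proof}

\section{Finite-state structures on free products}\label{s:rigid}
We now turn to the converse. In this section, $G=A*B$ is a free product of nontrivial, finitely generated, torsion-free groups. We assume that $G$ has a faithful structure over $X$ and a finite generating set $Q$ which is closed under sections.

The set $S=Q\cup Q^{-1}\cup\{1\}$ is also closed under sections. Let $|\cdot|$ and $d$ be the word length and the left-invariant word metric for $S$. By \eqref{e:cocycle},
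\begin{equation}\label{e:lip}
d(\Phi_u(g),\Phi_u(h))=|\Phi_{u\cdot g}(g^{-1}h)|\leq d(g,h).
\end{equation}
Let $G_u$ be the stabilizer of the word $u$, and let $\phi_u\colon G_u\to G$ be the restriction of $\Phi_u$. This restriction is a homomorphism. Put
\[Y=\{y\in X:\phi_y\text{ is injective}\}.\]
The kernels of $\phi_y$ and $\phi_{y\cdot g}$ are conjugate, so $Y$ and $Y^*$ are $G$-invariant. By \eqref{e:cocycle}, $\phi_u$ is injective for every $u\in Y^*$.

Our aim is to show that $G$ acts faithfully on $Y^*$, and that each $\Phi_u$ with $u\in Y^*$ is an automorphism of the Cayley graph.

\subsection{Discarding letters}
An element of $G$ is {\bf hyperbolic} if it fixes no vertex of the Bass--Serre tree of $A*B$. We refer to \cite{Serre} for the basic facts about this tree.

\begin{lemma}\label{l:normal}
Let $H\leq G$ contain a hyperbolic element. Then every nontrivial normal subgroup of $H$ contains a hyperbolic element, and any finitely many nontrivial normal subgroups of $H$ have nontrivial intersection.
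\end{lemma}
\begin{proof}
Edge stabilizers are trivial, so a nontrivial element fixes at most one vertex. The product of two nontrivial elements which fix different vertices is hyperbolic. Hence a nontrivial subgroup without hyperbolic elements fixes a unique vertex, and its normalizer fixes that vertex too. This gives the first claim.

Suppose that two nontrivial normal subgroups $N_1$ and $N_2$ of $H$ intersect trivially. Then they commute, so $N_2$ lies in the centralizer of a hyperbolic element $g\in N_1$. This centralizer is infinite cyclic, whence $N_2\cap\langle g\rangle\neq1$, a contradiction. The second claim follows by induction.
\end{proof}

\begin{lemma}\label{l:faithful}
The action of $G$ on $Y^*$ is faithful.
\end{lemma}
\begin{proof}
Suppose that $g\neq1$ acts trivially on $Y^*$. Let $N$ be the normal subgroup of elements which fix all words $ux$ with $u\in Y^*$ and $x\in X$. Then $N$ contains $g^{|X|!}$, so $N\neq1$. We have $\phi_u(N)\leq N$ for all $u\in Y^*$.

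Put
\[R=N\cap\bigcap_{x\in X\setminus Y}\ker\phi_x.\]
The finite index subgroup $\ker\pi$ contains $N$. It meets each $\ker\phi_x$ in this intersection nontrivially, because $G$ is torsion-free. Lemma \ref{l:normal}, applied to $\ker\pi$, shows that $R\neq1$.

Choose a ball about $1$ whose intersection $N_0$ with $N$ contains a hyperbolic element and a nontrivial element of $R$. Let $H=\langle N_0\rangle$. For $u\in Y^*$, the map $\phi_u$ is injective and does not increase length, so it permutes the finite set $N_0$. The maps $\phi_u$ therefore restrict to finitely many automorphisms of $H$.

The subgroup $R\cap H$ is nontrivial and normal in $H$. By Lemma \ref{l:normal}, there is an element $h\neq1$ of $H$ such that $\phi_u(h)\in R$ for every $u\in Y^*$. A word which is not in $Y^*$ begins with some $ux$, where $u\in Y^*$ and $x\notin Y$. The element $h$ fixes $ux$, and $h|_{ux}=\phi_x(\phi_u(h))=1$. So $h$ acts trivially on $X^*$, a contradiction.
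\end{proof}

\subsection{Sections cannot be much shorter}
We say that a product $gh$ is {\bf clean} if its free product normal form is the concatenation of the normal forms of $g$ and $h$. There is a constant $D$ with the following property:
\begin{equation}\label{e:cut}
\text{if $gh$ is clean, then every path from $1$ to $gh$ passes within distance $D$ of $g$.}
\end{equation}
Paths are taken in the Cayley graph for $S$. Indeed, for a finite generating set contained in $A\cup B$, every such path passes through $g$. Each edge for $S$ can be replaced by a path of bounded length in those generators.

Fix nontrivial elements $a\in A$ and $b\in B$, and put $c=\max(|a|,|b|)$.

\begin{lemma}\label{l:rough}
Let $C=4D$. For all $u\in Y^*$ and $t\in G$, we have $|\Phi_u(t)|\geq|t|-C$.
\end{lemma}
\begin{proof}
Let $\delta>0$ be the exponential growth rate of $(G,S)$, and let
\[P(s)=\sum_{g\in G}e^{-s|g|},\]
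which is finite for $s>\delta$. The sizes of spheres are submultiplicative, so the sphere of radius $n$ has at least $e^{\delta n}$ elements. Hence $P(s)\to\infty$ as $s$ decreases to $\delta$.

Let $O$ be the orbit of $u$, and let $k=|O|$. For $v\in O$, the map $\Phi_v$ is at most $k$-to-one. Indeed, if $v\cdot g=v\cdot h$ and $g|_v=h|_v$, then $gh^{-1}\in\ker\phi_v=1$. Consequently
\begin{equation}\label{e:upper}
\sum_{v\in O}\sum_{w\in G}e^{-s|\Phi_v(w)|}\leq k^2P(s).
\end{equation}

Suppose that $|\Phi_u(t)|\leq|t|-4D-1$. In particular, $t\neq1$. For each $w\in G$, fix a geodesic $\gamma_w$ from $1$ to $w$. To each pair $(g,h)\in G\times G$, assign elements $f,f'\in\{1,a,b\}$ such that the normal form of
\[w=gftf'h\]
is the concatenation of the normal forms of its five factors. Put $p=gf$ and $v=u\cdot p^{-1}\in O$. Let $m(w,v)$ be the number of pairs $(g,h)$ which give rise to $(w,v)$ in this way.

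By \eqref{e:cut}, the geodesic $\gamma_w$ has vertices $x$ and $x'$ within distance $D$ of $p$ and $pt$ respectively. The segment of $\gamma_w$ between them has length between $|t|-2D$ and $|t|+2D$. Since $v\cdot p=u$, formula \eqref{e:lip} gives
\[d(\Phi_v(x),\Phi_v(x'))\leq 2D+|\Phi_u(t)|\leq d(x,x')-1.\]
So $\Phi_v$ shortens this segment by at least one.

Given $w$ and $x$, the number of possibilities for $(p,f,f')$ is bounded, and these determine $(g,h)$. The segments also have bounded length. Thus there is a constant $M$, independent of $w$ and $v$, such that at least $m(w,v)/M$ of the segments associated to $(w,v)$ are pairwise edge-disjoint. The triangle inequality along $\gamma_w$ yields
\[|\Phi_v(w)|\leq|w|-m(w,v)/M.\]
For $s\geq\delta$ and $z\geq0$ we have $ze^{-sz}\leq1/\delta$. Taking $z=m(w,v)/M$, we obtain
\[m(w,v)\,e^{-s|w|}\leq\frac{M}{\delta}\,e^{-s|\Phi_v(w)|}.\]
Finally, $|w|\leq|g|+|h|+|t|+2c$. Summing over all pairs $(g,h)$ and using \eqref{e:upper}, we get
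\[P(s)^2\leq e^{s(|t|+2c)}\sum_{v,w}m(w,v)\,e^{-s|w|}\leq e^{s(|t|+2c)}\,\frac{Mk^2}{\delta}\,P(s).\]
So $P(s)$ stays bounded as $s$ decreases to $\delta$, a contradiction.
\end{proof}

\subsection{Sections are automorphisms of the Cayley graph}
\begin{prop}\label{p:aut}
For every $u\in Y^*$, the map $\Phi_u$ is an automorphism of the Cayley graph of $(G,S)$ which fixes $1$.
\end{prop}
\begin{proof}
It suffices to show that all of these maps are injective. Indeed, each one then permutes every ball about $1$, and \eqref{e:cocycle} shows that it maps the neighbors of each vertex onto the neighbors of its image.

Let $\Sigma$ be the set of pointwise limits of the maps $\Phi_u$, for $u\in Y^*$. These maps preserve the finite balls about $1$, so $\Sigma$ is closed under composition. By \eqref{e:lip} and Lemma \ref{l:rough}, every $\Theta\in\Sigma$ fixes $1$ and satisfies
\begin{equation}\label{e:sigma}
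d(x,x')-C\leq d(\Theta(x),\Theta(x'))\leq d(x,x').
\end{equation}

Suppose that injectivity fails. By \eqref{e:lip}, there are $u\in Y^*$ and $g\neq1$ with $\Phi_u(g)=1$. Then $\Phi_u(gh)=\Phi_{u\cdot g}(h)$ for all $h$. On each ball, the iterates $\Phi_u^{n!}$ and $\Phi_u^{n!-1}$ are eventually independent of $n$. Call their limits $E$ and $\Psi$. We have $E=\Psi\circ\Phi_u$ and $E\circ E=E$. By \eqref{e:sigma}, the latter identity implies that $d(E(h),h)\leq C$ for all $h$.

The map $\Theta=\Psi\circ\Phi_{u\cdot g}$ lies in $\Sigma$ and satisfies $\Theta(h)=E(gh)$. By induction on $m$,
\[d(\Theta^m(h),g^mh)\leq mC\qquad\text{for all }h\in G\text{ and }m\geq1.\]
We will deduce that $|g^m|$ is bounded, which is impossible in a torsion-free group.

Fix $m$. By symmetry, we may assume that the normal form of $g^{-m}$ ends with an element of $A$. For a large $n$, put $h_\pm=b^{\pm1}(ab)^n$. If $h'$ is an initial segment of the normal form of $h_\pm$, then $g^{-m}h'$ is clean, so $|g^{-m}h'|\geq|g^m|-D$ by \eqref{e:cut}. Passing through these points, we get a path from $g^{-m}h_-$ to $g^{-m}h_+$ all of whose vertices have length at least $|g^m|-D-c$.

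Apply $\Theta^m\in\Sigma$ to this path. We obtain a path all of whose vertices have length at least
\[\rho=|g^m|-D-c-C,\]
and whose endpoints are within distance $mC$ of $h_-$ and $h_+$. If $n$ is large enough, we can extend it to a path from $h_-$ to $h_+$ whose vertices still have length at least $\rho$.

On the other hand, $h_-^{-1}h_+$ is the clean product of $(ab)^{-n}$ and $b^2(ab)^n$. By \eqref{e:cut}, the path passes within distance $D$ of $h_-(ab)^{-n}=b^{-1}$. Hence $\rho\leq D+c$, and $|g^m|\leq 2D+2c+C$.
\end{proof}

\section{Passing to the free factors}
We keep the notation of Section \ref{s:rigid}, and assume in addition that $A$ and $B$ are one-ended. In particular, they are noncyclic and freely indecomposable.

Let $L$ be the automorphism group of the Cayley graph of $(G,S)$. It is a compactly generated, totally disconnected, locally compact group, and its vertex stabilizers are compact and open. We regard $G$ as a discrete subgroup of $L$, acting by left translations. In $L$, formula \eqref{e:cocycle} reads
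\begin{equation}\label{e:inL}
\Phi_u\,g=(g|_u)\,\Phi_{u\cdot g}\qquad(u\in Y^*,\ g\in G).
\end{equation}
In particular, $\Phi_u$ conjugates $G_u$ to $\phi_u(G_u)$. The latter subgroup has finite index, because finitely many of its cosets cover $\Phi_u(G)=G$. So $\Phi_u$ commensurates $G$.

Let $\Delta\leq L$ be generated by $G$ and the elements $\Phi_y$, for $y\in Y$. This group is finitely generated, and it commensurates $G$.

\subsection{Normal subgroups and an invariant tree}
\begin{lemma}\label{l:core}
No nontrivial subgroup of $G$ is normal in $\Delta$.
\end{lemma}
\begin{proof}
Let $g$ belong to such a subgroup, and put $e=|Y|!$. For $u\in Y^*$, the element $\Phi_ug\Phi_u^{-1}$ lies in $G$. Evaluating at the vertex $1$ shows that it equals $g|_u$. The same holds for $g^e$, so $(g^e)|_u=(g|_u)^e$ acts trivially on $Y$. Thus $g^e$ acts trivially on $Y^*$. By Lemma \ref{l:faithful} and torsion-freeness, $g=1$.
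\end{proof}

We will use Abels' version of Stallings' theorem (see \cite{Ab,KM}). It states that if a totally disconnected locally compact group acts transitively, with compact open vertex stabilizers, on a connected locally finite graph with more than one end, then it splits nontrivially over a compact open subgroup.

\begin{lemma}\label{l:tree}
The group $L$ acts on a tree $T$ with compact open pointwise edge stabilizers, in such a way that $G$ acts on $T$ without inversions and with trivial edge stabilizers. The quotient $G\backslash T$ is a single edge with distinct endpoints, and its two vertex groups are conjugates of $A$ and $B$.
\end{lemma}
\begin{proof}
By Abels' theorem, $L$ acts without inversions on a tree $T'$ which has no leaves, has one orbit of edges, and has compact open edge stabilizers. Since $G$ is discrete and torsion-free, its edge stabilizers are trivial. Since $L$ is the product of $G$ and a compact subgroup, $G$ has finitely many orbits of edges.

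Hence $G$ is the free product of the vertex groups of $G\backslash T'$ and of the fundamental group of that finite graph. By uniqueness of the Grushko decomposition, $G\backslash T'$ is a tree with at most two nontrivial vertex groups. If there are two, they are conjugates of $A$ and $B$.

A leaf of $G\backslash T'$ with trivial group would lift to a leaf of $T'$. So $G\backslash T'$ is a segment whose end groups are conjugates of $A$ and $B$, and whose interior groups are trivial. We obtain $T$ by erasing the vertices of valence two from $T'$.
\end{proof}

\subsection{The proof of Theorem \ref{t:main}}
\begin{proof}[Proof of Theorem \ref{t:main}]
Theorem \ref{t:closure} shows that (3) implies (2), and (2) implies (1) by definition. Assume (1). We will show that $A$ is bireversible, the argument for $B$ being the same.

Replacing $A$ by a conjugate, we may assume that it is the stabilizer in $G$ of a vertex $o$ of $T$. Let $K$ be the pointwise stabilizer in $L$ of an edge at $o$. Let $L^0\leq L$ be the subgroup, of index at most two, which preserves both classes of the bipartition of $T$. Let $L_o$ be the stabilizer of $o$. The group $G$ acts simply transitively on the edges of $T$, and $A$ acts simply transitively on the edges at $o$. Hence
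\[L^0=GK,\qquad L_o=AK,\qquad G\cap K=1.\]

For $k\in K$ and $g\in G$, we can therefore write uniquely
\[kg=g_k\,k^g,\qquad g_k\in G,\quad k^g\in K.\]
The rule $k\mapsto k^g$ is a right action of $G$ on $K$, and $(gh)_k=g_k\,h_{k^g}$. The stabilizer of $k$ is $G\cap k^{-1}Gk$, so every element of $K\cap\Delta$ has a finite orbit. If $g\in A$, then $g_k\in A$.

The group $\Delta^0=\Delta\cap L^0$ is finitely generated. As $L^0=GK$, there is a finite nonempty symmetric set $F_0\subset K\cap\Delta$ such that $G$ and $F_0$ generate $\Delta^0$. Let $F$ be the union of the $G$-orbits of the elements of $F_0$, which is a finite set. The action $k\mapsto k^g$ and the sections $g_k$ give $A$ a self-similar structure over the alphabet $F$.

Let $S_A$ be a finite symmetric generating set of $A$, and put $Q_A=A\cap KS_AK$. This is a symmetric generating set of $A$, and it is finite because $KS_AK$ is compact. For $k\in K$, the map $g\mapsto g_k$ is the permutation which $k$ induces on $L_o/K\cong A$. It preserves $Q_A$, since $g_k\in KgK$. So it permutes $Q_A=Q_A^{-1}$, and it remains only to show that the structure is faithful.

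Let $M$ be the kernel of the action of $A$ on $F^*$, and suppose that $M\neq1$. For $m\in M$ and $k\in F$ we have $k^m=k$, so that
\[kmk^{-1}=m_k\in M.\]
Let $N$ be the normal closure of $M$ in $G$. For $k\in F$, $g\in G$ and $m\in M$, we have $k^g\in F$, and hence
\[k\,(gmg^{-1})\,k^{-1}=g_k\,\big(k^g\,m\,(k^g)^{-1}\big)\,g_k^{-1}\in N.\]
Since $F_0$ is symmetric, it follows that $N$ is normal in $\Delta^0$. If $\Delta=\Delta^0$, this contradicts Lemma \ref{l:core}.

Otherwise, choose $\tau\in\Delta\setminus\Delta^0$. Since $\tau$ commensurates $G$ and $N$ is infinite, $\tau N\tau^{-1}\cap G$ is a nontrivial normal subgroup of $G$. By Lemma \ref{l:normal}, the group $N\cap\tau N\tau^{-1}$ is nontrivial. It is normal in $\Delta$ and contained in $G$, which again contradicts Lemma \ref{l:core}. Therefore $M=1$.
\end{proof}

\subsection{The proof of Corollary \ref{c:raag}}
\begin{proof}[Proof of Corollary \ref{c:raag}]
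The bireversible Bellaterra automaton has three states, which generate $\bZ/2*\bZ/2*\bZ/2$ (see \cite[Theorem 1.10.2]{Nek}). Its section maps permute each sphere. Hence the subgroup of elements of even length, which is free of rank two, is bireversible, with the six elements of length two as states. The bireversible Aleshin automaton generates a free group of rank three \cite{VV}. By Theorem \ref{t:closure}, every free group of finite rank at least two is bireversible.

Partition the vertices of $\gam$ according to their links. Each class spans no edges, and two classes are joined either by all possible edges or by none. If every class has at least two elements, then $A(\gam)$ is a graph product of nonabelian free groups, and Theorem \ref{t:closure} applies. Starting from an arbitrary graph $\gam$, we obtain a graph $\gam'$ of this kind by replacing each vertex with two non-adjacent copies. Killing one copy of each vertex retracts $A(\gam')$ onto $A(\gam)$.

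Finally, $\bZ^2*\bZ^2$ is self-similar by Theorem \ref{t:selfsim}. The group $\bZ^2$ is one-ended, and it is not bireversible by Klimann's theorem \cite{Kl}. By Theorem \ref{t:main}, $\bZ^2*\bZ^2$ is not an automaton group.
\end{proof}

\end{document}
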